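\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,times,hyperref}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\bits}{\{0,1\}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\ind}{\mathbf{1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{$3$-Query RLDCs Below Quadratic Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $k$-bit messages admit $3$-query relaxed locally decodable codes (RLDCs) of length $o(k^2)$, with constant alphabet size and perfect completeness. This improves the length $k^2\poly(\log k)$ of [Gur, Minzer, Weissenberg, Zheng, 2025], who asked whether sub-quadratic length is possible. Our codes come from a general transformation that turns any constant-query locally decodable code (LDC) into a saving over $k^2$.

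With known LDCs the saving is smaller than every power of $k$, and we prove that better LDCs are the only way to change this. For constant alphabets and small two-sided error, $3$-query RLDCs of length $k^{2-\Omega(1)}$ exist \emph{if and only if} constant-query LDCs of polynomial length exist. Finally, we determine the optimal exponent when a symbol may have $k^{o(1)}$ bits: the shortest non-adaptive $3$-query RLDCs then have length $k^{3/2\pm o(1)}$.
\end{abstract}

\section{Introduction}
A locally decodable code lets one recover any bit of a message from a few symbols of a noisy codeword. The main question about these codes is how long they must be when the number of queries is constant. We use the following terminology.

\begin{definition}
An \emph{LDC family of length $\Lambda$}, where $\Lambda(m)\ge\max(m,2)$, consists of codes $\mc E\colon\bits^m\to\Sigma^n$ with $n\le\Lambda(m)$, one for each $m$, and randomized decoders. Given $i\in[m]$ and a word that is $\delta$-close to $\mc E(x)$, the decoder reads at most $q$ symbols and outputs $x_i$ with probability at least $\frac12+\gamma$. Here $\Sigma$, $q$ and $\delta,\gamma>0$ do not depend on $m$.

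The family is \emph{exact} if the decoder is non-adaptive, never errs on a codeword, and reads each position with probability $O(1/n)$.
\end{definition}

Whether there is an LDC family of polynomial length has been open since the work of Katz and Trevisan~\cite{KT}.

\subsection{Relaxed Locally Decodable Codes}
Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan~\cite{BGHSV} showed that polynomial length becomes possible once the decoder may abort on corrupted words.

\begin{definition}
A code $\mc C\colon\bits^k\to\Sigma^n$ is a $q$-query RLDC with radius $\delta$, completeness $c$ and soundness error $s$ if it has a $q$-query decoder such that for all $x\in\bits^k$ and $i\in[k]$:
\begin{itemize}
\item \textbf{Completeness:} on $\mc C(x)$, the decoder outputs $x_i$ with probability at least $c$.
\item \textbf{Soundness:} on a word $\delta$-close to $\mc C(x)$, its output is outside $\{x_i,\bot\}$ with probability at most $s$.
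\end{itemize}
The code has \emph{success rate} $\rho$ if, on every word $\delta$-close to $\mc C(x)$, at least $\rho k$ indices are decoded correctly with probability at least $2/3$. Unless stated otherwise, $c=1$ and $s=1/3$.
\end{definition}

\paragraph{Constructing RLDCs.}
The codes of~\cite{BGHSV} have length $k^{1+O(1/q)}$ for large constant $q$. Gur, Minzer, Weissenberg and Zheng~\cite{GMWZ} reached $q=3$, with constant radius and alphabet size and with length $k^2\poly(\log k)$. Since $3$-query LDCs need length $\tilde\Omega(k^3)$~\cite{AGKM}, this separated the two notions. To our knowledge their bound is the best known for three queries. They asked for either a matching lower bound or a sub-quadratic construction.

\paragraph{Limitations of RLDCs.}
Binary $2$-query RLDCs have exponential length~\cite{BBC}. Building on~\cite{GL}, Goldberg, Gur and Saraogi~\cite{GGS1,GGS2} proved that $n\ge k^{1+\Omega(1/q)}$. For $q=3$, the exponent in~\cite[Theorem 1]{GGS2}, which allows adaptivity and two-sided error, approaches $7/6$. In some cases an RLDC is itself an LDC. This holds for binary linear codes with three queries~\cite{GKMM}, and for non-adaptive decoders with $c=1$ and $s<|\Sigma|^{-q}$~\cite{CLM}.

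\subsection{Main Results}
\subsubsection{Sub-quadratic $3$-Query RLDCs}
Our first result goes below $k^2$ in the model of~\cite{GMWZ}.

\begin{theorem}\label{thm:main}
For every integer $t\ge2$ there is an alphabet $\Sigma$ such that, for all large $k$, there is a non-adaptive $3$-query RLDC $\mc C\colon\bits^k\to\Sigma^n$ with radius $1/16$, relative distance at least $1/5$, and
\[
n\le \frac{k^2}{2^{(\log\log\log k)^t}}.
\]
At each radius $\delta\le1/16$, its success rate is at least $1-16\delta$.
\end{theorem}

We obtain it by feeding Efremenko's codes~\cite{Efr} to the following transformation.

\begin{theorem}\label{thm:transfer}
Fix an LDC family of length $\Lambda$ and $0<\eps\le1/12$. There are a constant $C$ and an alphabet $\Sigma$ such that the following holds for all large $k$. If $d,g$ are positive integers with
\[
g\ge\max(\log k,\Lambda(d)^C)\qquad\text{and}\qquad k\ge\Lambda(g)^C,
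\]
then there is a non-adaptive $3$-query RLDC $\mc C\colon\bits^k\to\Sigma^n$ with these properties:
\begin{itemize}
\item \textbf{Length.} $n\le k^2(\log\log k)^C/d$. The relative distance is at least $1/5$.
\item \textbf{Completeness.} At least $1-\eps$, and equal to $1$ if the family is exact.
\item \textbf{Soundness.} At each radius $\delta$, the error is at most $\eps+4\delta$ and the success rate is at least $1-16\delta$.
\end{itemize}
\end{theorem}

Shorter LDCs give a larger saving. A very recent preprint~\cite[Theorem 25]{PSM} gives constant-query LDCs of the length assumed in the next corollary. No other result of ours depends on it.

\begin{corollary}\label{cor:new}
An LDC family of length $2^{2^{O((\log\log m)^2)}}$ yields RLDCs as in Theorem~\ref{thm:transfer} of length
\[
k^2\big/2^{2^{\Omega((\log\log k)^{1/4})}}\le k^2/(\log k)^{\omega(1)}.
\]
\end{corollary}

\subsubsection{Polynomial Savings are Equivalent to Polynomial-Length LDCs}
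One would most like to know whether the exponent $2$ can be lowered. We show that this is the Katz--Trevisan problem in another form.

\begin{theorem}\label{thm:equiv}
The following are equivalent.
\begin{enumerate}
\item There is an LDC family of polynomial length.
\item There are an alphabet $\Sigma$ and constants $\eta,\delta>0$ and $c,s$ with $c-s>1/2$ such that, for all large $k$, there is a possibly adaptive $3$-query RLDC over $\Sigma$ with radius $\delta$, completeness $c$, soundness error $s$ and length at most $k^{2-\eta}$.
\end{enumerate}
Given the first item, $c$ and $1-s$ may be taken arbitrarily close to $1$, with $c=1$ if the family is exact.
\end{theorem}

In the model of~\cite{GMWZ}, length $k^{1.99}$ would therefore give polynomial-length constant-query LDCs. A lower bound of $k^{2-o(1)}$ for all constant alphabets would rule out exact ones.

\subsubsection{The Optimal Exponent over Larger Alphabets}
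This obstacle is specific to small alphabets. For larger ones we find the exponent unconditionally.

\begin{theorem}\label{thm:large}
Every non-adaptive $3$-query RLDC $\mc C\colon\bits^k\to\Sigma^n$ with radius $\delta$ has
\[
n\ge\Omega_\delta\big(k^{3/2}/\log^3|\Sigma|\big).
\]
Conversely, there are such codes with $\delta=1/16$, $\log|\Sigma|=k^{o(1)}$ and $n=k^{3/2+o(1)}$.
\end{theorem}

\subsection{Techniques in our Construction}
A codeword in~\cite{GMWZ} holds an encoding of $x$ and, for each index, a $2$-query decodable PCP (dPCP) of size $k\,\poly(\log k)$. The encoding can be trusted because it is read at a uniformly random place. The dPCP may be corrupted entirely. We make three changes.

\paragraph{Certifying one block.}
We cut $x$ into $d$ blocks and let each proof speak about one block only, which makes it $d$ times shorter. The trusted query must still spread over the whole trusted part, so we apply an LDC across the blocks, as in the balancing technique of~\cite{CGKS}. Decoding this LDC takes too many queries. We therefore store the answers on one side of the dPCP and compare a random one of them with the trusted part. That side grows by a factor $\poly(\Lambda(d))$, which is more than we saved.

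\paragraph{Sharing the large side.}
To recover the loss, a group of $g$ indices shares the large side. The common dPCP decodes a random symbol of an LDC encoding of the group. Each index keeps its own version of the small side, packed into tuples according to its own LDC queries.

\paragraph{Removing the logarithms.}
With Efremenko's codes the resulting $d$ is too small to offset a $\poly(\log k)$ overhead. We reduce the overhead to $\poly(\log\log k)$ by using a tensor code as the trusted encoding. An outer dPCP handles a single row and inner dPCPs handle the short columns. They are combined by the composition method of~\cite{MR,DH}, which~\cite{GMWZ} extended to dPCPs.

\subsection{Techniques in our Lower Bounds}
The works~\cite{GKMM,CLM} split the positions into heavy and light ones. For Theorem~\ref{thm:equiv} we add a medium class. A run that reads a heavy and a light position reads at most one medium position. On such runs the best medium symbols can be chosen one at a time, so their effect can be estimated from a constant number of light queries. This gives a family of locally estimable functions that separates the codewords. A shattering lemma of the kind proved in~\cite{ABCH,RV} then extracts an LDC. The link between shattering and LDCs was used earlier by Bri\"et, Dvir and Gopi~\cite{BDG}.

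The lower bound in Theorem~\ref{thm:large} follows the sampling method of~\cite{GL}, with Janson's inequality as in~\cite{GGS1}. What is new is a sharp classification of the query triples.

\subsection{Discussion and Open Problems}
We do not determine the exponent for constant alphabets. For non-adaptive decoders it lies in $[3/2,2]$, and Theorem~\ref{thm:equiv} shows what lowering the upper end would take. The completeness error in that theorem would disappear if every LDC family could be made exact at polynomial cost, which we do not know how to do. Our statements concern existence, and we make no claims about running time.

\section{Preliminaries}
\paragraph{Notations.}
Logarithms are in base $2$ and distances are relative. A \emph{weighted graph} is a bipartite multigraph with a distribution on its edges. We always delete edges of weight zero and isolated vertices. A \emph{table} assigns a label to each vertex of one side.

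\subsection{Error-Correcting Codes}
\begin{fact}[\cite{GI}; see {\cite[Lemma 2.1]{GMWZ}}]\label{fact:code}
For each $\eps>0$ there is an alphabet $\Gamma$ such that, for every $m$, some code $\bits^m\to\Gamma^{O_\eps(m)}$ has distance at least $1-\eps$ and an encoding circuit of size $\tilde O_\eps(m)$.
\end{fact}

We present our RLDCs as three tables. The next lemma lays them out as a codeword.

\begin{lemma}\label{lem:layout}
Suppose $x\in\bits^k$ is encoded by tables $T_0,T_1,T_2$ over $\Sigma$ with at most $S$ entries each, and a non-adaptive decoder reads one entry of each. Assume that:
\begin{enumerate}
\item the distribution of the query to $T_0$ does not depend on the index $i$;
\item on the correct tables, the output is $x_i$ with probability at least $c\ge11/12$;
\item if $T_0$ is correct and $T_1,T_2$ are arbitrary, the output is outside $\{x_i,\bot\}$ with probability at most $\eps\le1/12$.
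\end{enumerate}
Then there is a non-adaptive $3$-query RLDC over $\Sigma$ with length at most $12S$, completeness $c$ and distance at least $1/5$. At each radius $\delta$ it has soundness error $\eps+4\delta$ and success rate $1-16\delta$.
\end{lemma}
\begin{proof}
Let $\nu(v)$ be the probability that entry $v$ is read when $i$ is uniform. Write down $\lceil3S\nu(v)\rceil$ copies of $v$, and let the decoder read a random copy. Then $n\le12S$, and each copy is read with probability at most $1/(3S)\le4/n$. This bound holds on average over $i$, and for the copies of $T_0$ it holds for every $i$.

On a $\delta$-close word, the query to $T_0$ is thus corrupted with probability at most $4\delta$. Choosing the copies of the entries of $T_1,T_2$ in advance and applying the third item gives the soundness bound. By Markov's inequality, at most a $16\delta$ fraction of the indices meet a corruption with probability above $1/4$. The others are decoded correctly with probability at least $c-1/4\ge2/3$. Finally, if two distinct messages have $\delta$-close encodings then $c\le\eps+4\delta$, so $\delta>1/5$.
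\end{proof}

\subsection{Sparse Couplings and Samplers}
\begin{fact}\label{fact:coupling}
Every distribution on a finite product $\Omega_1\times\dots\times\Omega_r$ has the same marginals as some distribution on at most $\sum_j|\Omega_j|$ points of its support.
\end{fact}
Indeed, the marginals impose $\sum_j|\Omega_j|$ linear equations, and we may take a vertex of the polytope of non-negative solutions. The next lemma is a weighted form of the standard expander sampler.

\begin{lemma}\label{lem:sampler}
For all $s\in\mathbb N$ and $\eps>0$ there is $r$ such that the following holds. For each distribution $\nu$ on $m$ points there is a random tuple $(v_1,\dots,v_r)$, taking $O_{s,\eps}(m)$ values, such that each $v_j$ has law $\nu$, and all $[0,1]$-valued functions $f_1,\dots,f_s$ satisfy
\[
\E\Big[\max_\beta\frac1r\sum_{j}f_\beta(v_j)\Big]\le\max_\beta\E_{\nu}[f_\beta]+\eps.
\]
\end{lemma}
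\begin{proof}
Put $\eta=\eps/(2s)$ and $M=\lceil m/\eta\rceil$. Split $[0,1)$ into intervals of lengths $\nu(v)$, and let $\iota(\theta)$ be the point whose interval contains $\theta$. For some $r=r(\eta)$ there is an $r$-regular bipartite multigraph on $M+M$ vertices with normalized second singular value at most $\eta$. Write it as a union of permutations $\pi_1,\dots,\pi_r$ of $\{0,\dots,M-1\}$. Choose $z\in\{0,\dots,M-1\}$ and $\theta\in[0,1)$ uniformly, and set $v_j=\iota((\pi_j(z)+\theta)/M)$.

Each $v_j$ has law $\nu$. For fixed $z$, the tuple changes with $\theta$ only when one of its $r$ arguments crosses an endpoint of an interval. Each endpoint is crossed for $r$ pairs $(z,j)$, so there are at most $M+rm$ tuples.

Now fix $\theta$ and $\beta$. At most $m$ of the cells $[z/M,(z+1)/M)$ meet two intervals, so the mean of $z\mapsto f_\beta(\iota((z+\theta)/M))$ is within $\eta$ of $\E_\nu f_\beta$. By the spectral bound, $\frac1r\sum_jf_\beta(v_j)$ differs from this mean by at most $\eta$ in expected absolute value. Summing over $\beta$ gives a total error of at most $2s\eta=\eps$.
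\end{proof}

\section{Decodable PCPs with Decoding Degree One}
We need quasi-linear dPCPs over constant alphabets in which each left vertex decodes a single index. In this section we derive them from two results of~\cite{GMWZ}, through a composition lemma that we use again in Section~\ref{sec:cert}.

\subsection{Definitions and the Starting Point}
A \emph{specification} over $\Gamma$ is a tuple $(Z,T,\mu,\{w_t\}_{t\in T})$. Here $Z\subseteq\bits^\ell$ is nonempty, $\mu$ is a distribution on $T$, and $w_t\colon Z\to\Gamma$. It has \emph{size at most $N$} if $\ell,|T|\le N$ and a circuit of size $N$ decides membership in $Z$ and computes all the values $w_t(z)$.

\begin{definition}
A dPCP for a specification is a weighted graph $(A\cup B,E)$ with label sets, constraints $\Phi_e$ with values in $\bits$, and, for each $a\in A$, an index $t(a)\in T$ and a map $D_a$ from labels to $\Gamma$. For a random edge $e=(a,b)$, the index $t(a)$ must have law $\mu$. It is an \emph{$(L,\eps)$-dPCP} if:
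\begin{itemize}
\item \textbf{Completeness.} For each $z\in Z$, some tables $P,Q$ satisfy all constraints and have $D_a(P(a))=w_{t(a)}(z)$ for all $a$.
\item \textbf{Soundness.} For all tables $P,Q$ and all $h\colon T\times\Gamma\to[0,1]$,
\[
\E_{e=(a,b)}\big[\Phi_e(P(a),Q(b))\cdot h\big(t(a),D_a(P(a))\big)\big]\le\eps+L\max_{z\in Z}\E_{t\sim\mu}[h(t,w_t(z))].
\]
\end{itemize}
\end{definition}

In the rest of this section, hidden constants and exponents may depend on $\eps$ and $\Gamma$. It is essential that $L$ does not depend on $\Gamma$.

\begin{theorem}[from {\cite[Theorems 8.4 and 10.3]{GMWZ}}]\label{thm:import}
For each $\eps>0$ there is $L$ such that, for every $\Gamma$, every specification of size $N$ over $\Gamma$ has $(L,\eps)$-dPCPs of both of the following kinds.
\begin{itemize}
\item \textbf{Outer.} There are $N\poly(\log N)$ vertices and $O(1)$ right labels. Left degrees and the bit length of left labels are $\poly(\log N)$. Each constraint has the form $\phi_e(\sigma)=\beta$. Validity of a left label, $\phi_e$ and $D_a$ have circuits of size $\poly(\log N)$.
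\item \textbf{Hadamard.} There are $2^{O(N^2)}$ edges and $O(1)$ labels on both sides.
\end{itemize}
\end{theorem}
\begin{proof}
The cited theorems give these parameters, with perfect completeness and decoding degree one, for decoding a uniform coordinate of a satisfying assignment of a circuit. Their soundness is in terms of lists. For each left table there are at most $L$ satisfying assignments such that, for each right table, the probability of accepting and decoding a symbol inconsistent with all of them is at most $\eps/2$.

To pass to a specification, make $n_t=\lceil N\mu(t)\rceil$ copies of each $t$, so that $n=\sum_tn_t\in[N,2N]$. For $z\in Z$, form the word in $(\Gamma\times\bits)^n$ whose first components are the values $w_t(z)$ and whose second components spell $z$, padded with zeros. A circuit of size $O(N)$ recognizes these words. Take its dPCP, keep the first component of the decoded symbol, and multiply the weight of each edge that decodes a copy of $t$ by $\mu(t)n/n_t\le2$. Now $t(a)$ has law $\mu$. Accepted edges that are inconsistent with the list have weight at most $\eps$, and each $z$ in the list contributes at most $\E_t[h(t,w_t(z))]$.
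\end{proof}

\subsection{A Composition Lemma}
\begin{lemma}\label{lem:comp}
Let $(A\cup B,E)$ be a weighted graph and $\Sigma_B$ a finite set. For each $a\in A$, let $E_a$ be its set of edges and $\mu_a$ the conditional distribution on $E_a$. Suppose that $(Z_a,E_a,\mu_a,\{w_e\})$ is a specification over $\Gamma$ that has an $(L,\eps)$-dPCP $\mc D_a$ with $F_a$ edges and at most $s$ labels per side.

Then there is a weighted graph on $X\cup Y$ in which every edge lies \emph{over} an edge $e\in E$ and maps the labels of its endpoints to an \emph{output} in $(\Gamma\times\Sigma_B)\cup\{\bot\}$. It has the following properties, with constants depending only on $\eps,s,|\Sigma_B|$.
\begin{itemize}
\item \textbf{Size.} There are $O(\sum_aF_a)$ vertices, $O(\max_aF_a\cdot\sum_aF_a)$ edges and $O(1)$ labels.
\item \textbf{Structure.} A random edge lies over an edge distributed as in $E$. Each vertex of $X$ belongs to one $a\in A$, and its edges lie over $E_a$. The edges at a vertex of $Y$ lie over $O(1)$ edges of $E$.
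\item \textbf{Completeness.} For all $(z_a)\in\prod_aZ_a$ and $Q\colon B\to\Sigma_B$, there are tables under which every edge over $e=(a,b)$ outputs $(w_e(z_a),Q(b))$.
\item \textbf{Soundness.} For all tables and all $H\colon E\times\Gamma\times\Sigma_B\to[0,1]$, with $H(e,\bot)=0$,
\[
\E[H(e,\mathrm{output})]\le2\eps+L\max_{(z_a),Q}\ \E_{e=(a,b)}[H(e,w_e(z_a),Q(b))].
\]
\end{itemize}
\end{lemma}
\begin{proof}
Sample $a$ as the left endpoint of a random edge, and then sample an edge $(a',b')$ of $\mc D_a$. The index $t(a')\in E_a$ is distributed as a random edge of $E$. Let $b$ be its right endpoint, and let $\nu_b$ be the law of $a'$ given $b$. The supports of the $\nu_b$ are disjoint and have total size at most $\sum_aF_a$.

\paragraph{The construction.}
Let $X$ be the disjoint union of the right sides of the $\mc D_a$, with their labels. Apply Lemma~\ref{lem:sampler} to each $\nu_b$, with parameters $|\Sigma_B|$ and $\eps$. Let $Y$ consist of the resulting tuples $(b,a'_1,\dots,a'_r)$. A label for a tuple is $(\beta,\tau_1,\dots,\tau_r)$, where $\beta\in\Sigma_B$ and $\tau_j$ is a label for $a'_j$.

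To sample an edge, sample $b$, a tuple for $b$, a uniform $j\in[r]$, and an inner edge $e'=(a'_j,b')$ conditioned on $a'_j$. The new edge joins $b'$ to the tuple and lies over $t(a'_j)$. It outputs $(D_{a'_j}(\tau_j),\beta)$ if $\tau_j$ and the label of $b'$ satisfy $\Phi_{e'}$, and $\bot$ otherwise. Size and structure follow directly. For completeness, use the honest tables for $z_a$ in each $\mc D_a$ and put $\beta=Q(b)$.

\paragraph{Soundness.}
Let $\hat P$ be the table on $X$, and define
\[
f_\beta(a')=\max_\tau\ \Pr_{e'=(a',b')}\big[\Phi_{e'}(\tau,\hat P(b'))=1\mid a'\big]\cdot H(t(a'),D_{a'}(\tau),\beta).
\]
For every table on $Y$, Lemma~\ref{lem:sampler} gives
\[
\E[H(e,\mathrm{output})]\le\E\Big[\max_\beta\frac1r\sum_jf_\beta(a'_j)\Big]\le\eps+\E_b\Big[\max_\beta\E_{\nu_b}[f_\beta]\Big].
\]
Let $Q(b)$ attain the last maximum. Label each $a'$ in the support of $\nu_b$ by a $\tau$ attaining $f_{Q(b)}(a')$. The last expectation is then the average over $a$ of the left-hand side of the soundness condition of $\mc D_a$, for the function $h(e,\gamma)=H(e,\gamma,Q(b))$, where $e=(a,b)$. Applying that condition for each $a$ finishes the proof.
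\end{proof}

\subsection{Reducing the Alphabet}
\begin{theorem}\label{thm:dpcp}
For each $\eps>0$ there is $L(\eps)$ such that, for every $\Gamma$, every specification of size $N$ over $\Gamma$ has an $(L(\eps),\eps)$-dPCP with $N\poly(\log N)$ edges and $O(1)$ labels.
\end{theorem}
\begin{proof}
Suppose the statement holds with $F(N)$ edges, and let $L_1$ be its value of $L(\eps)$. Take the outer $(L_2,\eps/L_1)$-dPCP of Theorem~\ref{thm:import}. Let $Z_a$ be the set of valid labels of $a$, and put $w_e(\sigma)=(\phi_e(\sigma),D_a(\sigma))$. These specifications have size $\poly(\log N)$. Apply Lemma~\ref{lem:comp} with their $(L_1,\eps)$-dPCPs.

Make $X$ the left side, and give the vertices that belong to $a$ the index $t(a)$. Append to each label on $X$ a symbol $\gamma\in\Gamma$, which serves as the decoded value. An edge accepts if its output is $((\beta,\gamma),\beta)$ for this $\gamma$ and some $\beta$. Completeness is inherited. For soundness, take $H(e,(\beta',\gamma),\beta)=\ind[\beta'=\beta]\,h(t(a),\gamma)$. The resulting bound is
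\[
2\eps+L_1\Big(\eps/L_1+L_2\max_z\E_t[h(t,w_t(z))]\Big),
\]
so we have an $(L_1L_2,3\eps)$-dPCP, and $L_1L_2$ depends only on $\eps$.

After rescaling $\eps$, the statement therefore holds with $N\poly(\log N)\cdot F(\poly(\log N))^2$ edges. Start from the Hadamard dPCP and apply this step three times. The successive bounds are $2^{\poly(\log N)}$, then $N2^{\poly(\log\log N)}$, and then $N\poly(\log N)$.
\end{proof}

\section{Certificates with Doubly Logarithmic Overhead}\label{sec:cert}
In this section a string $z=(z_1,\dots,z_J)$ consists of $J$ segments of $m$ bits each. We certify a string $y$ determined by one segment, using two untrusted queries and one query to a trusted encoding of $z$.

\begin{theorem}\label{thm:cert}
For each $\xi>0$ and alphabet $\Xi$ there are an alphabet $\Gamma$ and a constant $C$ such that the following holds. Let $K=mJ$ be large and let $m,N\le\sqrt K$. Then there is a code $\mc C_0\colon\bits^K\to\Gamma^{n_0}$ with $n_0\le CK$ such that, for each $\ell\in[J]$ and each satisfiable circuit $V\colon\bits^m\times\Xi^N\to\bits$ of size at most $\sqrt K$, there is a weighted graph on $X\cup Y$ with these properties.
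\begin{itemize}
\item \textbf{Size.} There are at most $K(\log\log K)^C$ vertices and at most $C$ labels.
\item \textbf{Addresses.} Each $v\in X$ has an address $u(v)\in[N]$, and each label $\alpha$ for $v$ contains a claim $\mathsf{cl}(\alpha)\in\Xi$. For a random edge $(v,v')$, the address $u(v)$ is uniform.
\item \textbf{Constraints.} Each edge $e$ has a position $p(e)\in[n_0]$ and a predicate $\Psi_e$ on two labels and a symbol of $\Gamma$. For a random edge, $p(e)$ is uniform. The edges at a vertex of $Y$ have at most $C$ distinct positions.
\end{itemize}
Moreover, if $y$ is the unique string with $V(z_\ell,y)=1$, then:
\begin{itemize}
\item \textbf{Completeness.} There are tables $P,Q$ such that every edge $e=(v,v')$ has $\Psi_e(P(v),Q(v'),\mc C_0(z)_{p(e)})=1$ and $\mathsf{cl}(P(v))=y_{u(v)}$.
\item \textbf{Soundness.} For all tables $P,Q$,
\[
\Pr_{e=(v,v')}\big[\Psi_e(P(v),Q(v'),\mc C_0(z)_{p(e)})=1\ \wedge\ \mathsf{cl}(P(v))\ne y_{u(v)}\big]\le\xi.
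\]
\end{itemize}
\end{theorem}

\subsection{The Construction}
With $L(\cdot)$ as in Theorem~\ref{thm:dpcp}, set
\[
\eps=\xi/5,\qquad L_1=L(\eps),\qquad\eps_1=\eps/L_1,\qquad L_2=L(\eps_1),\qquad\eps_2=\eps_1/L_2.
\]
Let $M=\lceil\log^{2c}K\rceil$, for a constant $c$ that we fix below.

\paragraph{The code.}
Arrange $z$ in $M$ rows of $\lceil J/M\rceil$ whole segments, padding with zeros. A row has $K'$ bits, where $K/M\le K'\le2K/M$. Using Fact~\ref{fact:code}, encode each row by a code $\mc C_1\colon\bits^{K'}\to\Gamma_1^{n_1}$ of distance $1-\eps_2$. Since $N=o(K')$, we may assume that $N$ divides $n_1$, by padding a code of distance $1-\eps_2/2$. Fix a map $u\colon[n_1]\to[N]$ whose fibers have equal size.

Let $\mathsf{col}_t\in\Gamma_1^M$ be column $t$ of the encoded matrix. Encode it by a code $\mc C_2\colon\Gamma_1^M\to\Gamma^{n_2}$ of distance $1-\eps_1$, again from Fact~\ref{fact:code}. Put $\mc C_0(z)_{(t,p)}=\mc C_2(\mathsf{col}_t)_p$. The length is $n_0=n_1n_2=O(K)$, and the code does not depend on $\ell$ or $V$.

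\paragraph{The outer dPCP.}
Suppose segment $\ell$ lies in row $i_0$. For a candidate row $\zeta\in\bits^{K'}$, write $\zeta_\ell$ for its segment in that place. Consider the specification with a uniform index $t\in[n_1]$ and
\[
Z=\{(\zeta,y'):V(\zeta_\ell,y')=1\},\qquad w_t(\zeta,y')=(\mc C_1(\zeta)_t,\ y'_{u(t)}).
\]
It has size $\tilde O(K')$. Let $(A\cup B,E)$ be its $(L_2,\eps_1)$-dPCP from Theorem~\ref{thm:dpcp}, and let $E_t$ be the set of edges whose left endpoint has index $t$.

\paragraph{The inner dPCPs.}
Merge all left vertices of index $t$ into one vertex $t$. By Fact~\ref{fact:coupling}, the conditional distribution on $E_t$ has a coupling with the uniform distribution on $[n_2]$ that uses at most $|E_t|+n_2$ pairs $(e,p)$. These pairs are the edges at $t$, and $(e,p)$ has the same right endpoint as $e$.

Let $Z_t$ be the set of tuples $(\kappa,\chi,(\sigma_a)_{t(a)=t})$, with $\kappa\in\Gamma_1^M$ and $\chi\in\Xi$, such that $D_a(\sigma_a)=(\kappa_{i_0},\chi)$ for all these $a$. It is nonempty by completeness of the outer dPCP. For $e=(a,b)$, let $w_{(e,p)}$ map such a tuple to $(\sigma_a,\mc C_2(\kappa)_p,\chi)$. This specification has size $O(|E_t|)+\tilde O(M)$ and a constant alphabet. Take its $(L_1,\eps)$-dPCP from Theorem~\ref{thm:dpcp}, and let $F_t$ be its number of edges.

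\paragraph{The composed graph.}
Apply Lemma~\ref{lem:comp} to the merged graph. A vertex of $X$ that belongs to $t$ gets the address $u(t)$, and we append a claim to its label. An edge over $(e,p)$ with $e\in E_t$ gets the position $(t,p)$. Its predicate accepts if the output is $((\sigma,\gamma,\chi),\beta)$, where $\Phi_e(\sigma,\beta)=1$, $\gamma$ is the given symbol of $\Gamma$, and $\chi$ is the claim.

\subsection{Proof of Theorem~\ref{thm:cert}}
The statements about addresses, constraints and labels follow from Lemma~\ref{lem:comp}.

\paragraph{Size.}
None of the alphabets or error parameters depends on $M$. We may therefore fix $c=c(\xi,\Xi)$ such that $|E|\le K'\log^cK$ and $F_t\le(M+|E_t|)\log^c(M+|E_t|)$. In particular $|E|\le2K/\log^cK$. Splitting according to whether $|E_t|\le M$,
\[
\sum_tF_t\le2n_1M\log^c(2M)+2|E|\log^cK=O\big(K(\log\log K)^c\big).
\]

\paragraph{Completeness.}
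Let $\zeta^*$ be row $i_0$ of $z$, and take the honest outer tables for $(\zeta^*,y)$. Together with $\kappa=\mathsf{col}_t$ and $\chi=y_{u(t)}$, they give an element of each $Z_t$. Apply the completeness of Lemma~\ref{lem:comp}, with claims $y_{u(t)}$.

\paragraph{Soundness.}
Let $H((e,p),(\sigma,\gamma,\chi),\beta)$, for $e\in E_t$, be the indicator of
\[
\Phi_e(\sigma,\beta)=1,\qquad\gamma=\mc C_2(\mathsf{col}_t)_p,\qquad\chi\ne y_{u(t)}.
\]
The probability to be bounded is at most the expectation of $H$ on the output. To apply Lemma~\ref{lem:comp}, fix an element $(\kappa^t,\chi^t,(\sigma_a))$ of each $Z_t$ and a table on $B$. The indices $t$ with $\kappa^t\ne\mathsf{col}_t$ contribute at most $\eps_1$ to the expectation of $H$, since $p$ is uniform given $t$.

Each $a$ has only one index, so the labels $\sigma_a$ form a left table of the outer dPCP. The remaining indices contribute at most the left-hand side of its soundness condition, for
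\[
h(t,(\gamma_1,\chi))=\ind\big[\gamma_1=\mc C_1(\zeta^*)_t\ \wedge\ \chi\ne y_{u(t)}\big].
\]
Let $(\zeta,y')\in Z$. If $\zeta=\zeta^*$ then $y'=y$ by uniqueness, and $\E_t[h(t,w_t(\zeta,y'))]=0$. Otherwise this expectation is at most $\eps_2$, by the distance of $\mc C_1$. So the remaining indices contribute at most $\eps_1+L_2\eps_2=2\eps_1$. Lemma~\ref{lem:comp} now bounds the error by $2\eps+3L_1\eps_1=\xi$.\qed

\section{Transformations on LDCs}
Throughout this section we fix an LDC family of length $\Lambda$.

\subsection{Making the Decoder Robust}
Our RLDC decoder checks only one of the answers to an LDC decoder. We therefore need a wrong output to require almost all of the answers to be wrong.

\begin{lemma}\label{lem:robust}
For each $\xi>0$ there are constants $q,C$ and an alphabet $\Xi$ such that, for every $m$, there are a code $\mc E\colon\bits^m\to\Xi^N$ and a set $\mc R$ of seeds, with $N,|\mc R|\le\Lambda(m)^C$. A seed $\rho$ specifies queries $u_1,\dots,u_q\in[N]$ and a map $\psi_\rho\colon\Xi^q\to\{0,1,\bot\}$. Each $i\in[m]$ has a distribution $\mc R_i$ on seeds, and:
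\begin{itemize}
\item \textbf{Smoothness.} Under $\mc R_i$, each $u_r$ is uniform in $[N]$.
\item \textbf{Correctness.} For all $x$, we have $\psi_\rho(\mc E(x)_{u_1},\dots,\mc E(x)_{u_q})=x_i$ with probability at least $1-\xi$ over $\rho\sim\mc R_i$, and always if the family is exact.
\item \textbf{Robustness.} If $\psi_\rho(a)=0$ and $\psi_\rho(a')=1$, then $a$ and $a'$ agree on at most $\xi q$ coordinates.
\end{itemize}
\end{lemma}
\begin{proof}
Let $n$ be the length of the given code. If the family is not exact, we first smooth it as in~\cite{KT}. Make the decoder non-adaptive by reading its whole decision tree, which takes $q_0=O(1)$ queries. At most $\delta n$ positions are read with probability above $q_0/(\delta n)$. Treat them as holding a fixed symbol, without reading them. On codewords, the decoder still succeeds with probability at least $\frac12+\gamma$.

In either case, pad with uniform queries so that there are exactly $q_0$ queries. The expected number $\lambda(u)$ of queries to $u$ is at most $q_1/n$, for a constant integer $q_1>q_0$. Add $q_1-q_0$ dummy queries with law $(q_1/n-\lambda(u))/(q_1-q_0)$, and shuffle all the queries. Each query is now uniform. The majority of $h$ runs makes $q_2=hq_1$ uniform queries and errs with probability at most $e^{-\Omega(h)}$.

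Let $\ell=\lceil q_2\ln(1/\xi)\rceil$. The code $\mc E$ has one position for each $\ell$-tuple of old positions, holding the $\ell$ old symbols. Its decoder samples $\ell$ independent runs of the majority decoder, and queries all $q=q_2^\ell$ tuples made of one query from each run. It outputs $b$ if there are strings $a^1,\dots,a^\ell$, each making its run output $b$, such that the answer to every query $(j_1,\dots,j_\ell)$ is $(a^1_{j_1},\dots,a^\ell_{j_\ell})$. Otherwise it outputs $\bot$.

Each query is uniform. The error is at most $\ell e^{-\Omega(h)}\le\xi$ for a large constant $h$, and it is zero in the exact case. Answers that lead to opposite outputs differ in each of the $\ell$ strings, so they agree on at most a $(1-1/q_2)^\ell\le\xi$ fraction of the queries. Finally, a seed is determined by its queries and its map, so there are $O(N^q)$ seeds.
\end{proof}

\subsection{Making the Encoding Verifiable}
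The encoder of an arbitrary LDC need not have small circuits. We avoid this assumption by isolation.

\begin{lemma}\label{lem:isolate}
In the setting of Lemma~\ref{lem:robust}, with $1/\xi$ an integer, there is a circuit $V(x,\mathsf{adv},y)$ of size $\poly(\Lambda(m))$, where $\mathsf{adv}$ has $O(\log\Lambda(m))$ bits, with the following property. For each $x\in\bits^m$ there is $\mathsf{adv}(x)$ such that exactly one $y\in\Xi^N$ has $V(x,\mathsf{adv}(x),y)=1$. For every $i$, decoding this $y$ with $\rho\sim\mc R_i$ gives $x_i$ with probability at least $1-2\xi$, and always if the family is exact.
\end{lemma}
\begin{proof}
Round the probabilities in each $\mc R_i$ down to multiples of $\xi/|\mc R|$. Let $S_x$ be the set of $y$ such that, for every $i$, the seeds that do not decode $y$ to $x_i$ have rounded weight at most $\xi$. In the exact case, require instead that no seed in the support of $\mc R_i$ fails. Then $\mc E(x)\in S_x$, every $y\in S_x$ has the required decoding property, and the relation $y\in S_x$ has a circuit of size $\poly(\Lambda(m))$.

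Write $y$ with $\ell=O(N)$ bits. By~\cite{VV}, there is a distribution on affine subspaces of $\mathbb F_2^\ell$ that meets any given nonempty set in exactly one point with probability $\Omega(1/\ell)$. By a union bound, some list of $O(m\ell)$ subspaces contains such a subspace for each of the $2^m$ sets $S_x$. The advice names a subspace in the list, and $V$ checks that $y$ lies in it and in $S_x$.
\end{proof}

\section{The Final RLDC}
We now prove Theorem~\ref{thm:transfer}. Let $\xi\le\eps/6$ be the reciprocal of an integer.

\subsection{The Construction}
\paragraph{Blocks and groups.}
Pad $x$ with zeros and split it into $d$ blocks, each made of $J=\lceil k/(dg)\rceil$ groups of $g$ bits. Index the bits by $(j,\ell,i)\in[d]\times[J]\times[g]$. Apply Lemmas~\ref{lem:robust} and~\ref{lem:isolate} with $m=g$ to get $q,\Xi,N,\mc R,\psi$ and $V$.

Put $K=2gJ$. If the constant $C$ of Theorem~\ref{thm:transfer} is large enough, then $K=\Theta(k/d)$, the advice has at most $\log k\le g$ bits, and $2g$, $N$, $|\mc R|$ and the size of $V$ are all at most $\sqrt K$. Append to each group its advice, padded to $g$ bits. Block $j$ becomes a string $z^j$ of $J$ segments of $2g$ bits. Let $y^{j,\ell}$ be the unique string with $V(z^j_\ell,y^{j,\ell})=1$.

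Theorem~\ref{thm:cert} gives a code $\mc C_0$ over an alphabet $\Gamma$, whose size we may take to be a power of two, and a graph on $X_\ell\cup Y_\ell$ for each $\ell$. Let $P^{j,\ell},Q^{j,\ell}$ be its honest tables for $z^j$.

\paragraph{The code across the blocks.}
Apply Lemma~\ref{lem:robust} with $m=d$ and error $\xi/\log|\Gamma|$, separately to each bit of the symbols of $\Gamma$ and with a common seed. This gives a code $\mc E'\colon\Gamma^d\to(\Xi')^{N'}$ with seed set $\mc R'$, distributions $\mc R'_j$, uniform queries $u'_1,\dots,u'_{q'}$, and maps $\psi'_{\rho'}$ into $\Gamma\cup\{\bot\}$. Its error is at most $\xi$, and zero in the exact case. Answers that decode to different symbols of $\Gamma$ agree on at most $\xi q'$ coordinates. For large $C$ we have $N',|\mc R'|\le g$.

\paragraph{Packing the small side.}
Fix $\ell$ and $i$. Sample $\rho\sim\mc R_i$. For each $r\in[q]$, sample $v_r$ as the $X_\ell$-endpoint of a random edge, conditioned on $u(v_r)=u_r$. Addresses and queries are both uniform, so each $v_r$ is distributed as the endpoint of an unconditioned random edge. By Fact~\ref{fact:coupling}, there is a distribution $\Omega_{\ell,i}$ on at most $|\mc R|+q|X_\ell|$ such tuples $\omega=(\rho,v_1,\dots,v_q)$ with the same marginals.

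\paragraph{The tables.}
\begin{itemize}
\item For $p\in[n_0]$, the row $T_0(p,\cdot)$ is $\mc E'(\mc C_0(z^1)_p,\dots,\mc C_0(z^d)_p)$.
\item For $v'\in Y_\ell$ and $\rho'\in\mc R'$, the entry $T_1(j,\ell,v',\rho')$ holds $\beta=Q^{j,\ell}(v')$. For each position $p$ of an edge at $v'$, it also holds the answers $a_p=(T_0(p,u'_1),\dots,T_0(p,u'_{q'}))$.
\item For $\omega$ in the support of $\Omega_{\ell,i}$, the entry $T_2(j,\ell,i,\omega)$ holds $\alpha_r=P^{j,\ell}(v_r)$ for all $r\in[q]$.
\end{itemize}

\paragraph{The decoder.}
On index $(j,\ell,i)$:
\begin{enumerate}
\item Independently sample $\omega\sim\Omega_{\ell,i}$, $\rho'\sim\mc R'_j$, $r\in[q]$ and $r'\in[q']$. Then sample an edge $e=(v_r,v')$ conditioned on $v_r$, and put $p=p(e)$.
\item Read $T_2(j,\ell,i,\omega)$, $T_1(j,\ell,v',\rho')$ and $T_0(p,u'_{r'})$.
\item Compute $b=\psi_\rho(\mathsf{cl}(\alpha_1),\dots,\mathsf{cl}(\alpha_q))$ and $\gamma=\psi'_{\rho'}(a_p)$.
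\item Output $b$ if $\gamma\ne\bot$, $(a_p)_{r'}=T_0(p,u'_{r'})$ and $\Psi_e(\alpha_r,\beta,\gamma)=1$. Otherwise, or if an entry is malformed, output $\bot$.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:transfer}}
We check the assumptions of Lemma~\ref{lem:layout}. The decoder is non-adaptive and all entries have constant size. The edge $e$ is a random edge of the graph and is independent of $(\rho',r')$. Hence the query to $T_0$ is uniform for every index.

\paragraph{Length.}
Let $S_0=(k/d)\poly(\log\log k)$ bound $n_0$, $|\mc R|$ and the number of vertices of each graph. Then $T_0$ has at most $gS_0$ entries, $T_1$ has at most $dJ\cdot S_0\cdot g$, and $T_2$ has at most $dJg\cdot(q+1)S_0$. Each of these is $O(kS_0)$.

\paragraph{Completeness.}
Write $y=y^{j,\ell}$ and $\gamma^*=\mc C_0(z^j)_p$, and let $b^*$ be the bit being decoded. Call $\rho$ \emph{bad} if it does not decode $y$ to $b^*$. Call $\rho'$ \emph{bad} if it does not decode the correct row $T_0(p,\cdot)$ to $\gamma^*$. Some seed is bad with probability at most $3\xi$, and never in the exact case. On the correct tables, if neither seed is bad then $b=b^*$, $\gamma=\gamma^*$, and all checks pass.

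\paragraph{Soundness.}
Let $T_0$ be correct and $T_1,T_2$ arbitrary. If the output is $1-b^*$ and neither seed is bad, then one of the following cases occurs.
\begin{enumerate}
\item $\mathsf{cl}(\alpha_r)=y_{u(v_r)}$. The claims and the true answers $(y_{u_1},\dots,y_{u_q})$ are determined by $\omega$ and decode to opposite bits. As $r$ is independent of $\omega$, robustness bounds the probability of this case by $\xi$.
\item $\gamma\ne\gamma^*$. Then $a_p$ and the true answers decode to different symbols of $\Gamma$, yet they agree at $r'$. As $r'$ is independent of $(e,\rho')$, this case has probability at most $\xi$.
\item $\Psi_e(\alpha_r,\beta,\gamma^*)=1$ and $\mathsf{cl}(\alpha_r)\ne y_{u(v_r)}$.
\end{enumerate}
For the last case, define random tables as follows. Draw each $P(v)$ from the law of $\alpha_r$ given $v_r=v$. Independently draw one seed $\rho'\sim\mc R'_j$, and let $Q(v')$ be the label in $T_1(j,\ell,v',\rho')$. Given $v_r$, the decoder chooses $e$ independently of $(\omega,r,\rho')$. So $(e,\alpha_r,\beta)$ has the same law as $(e,P(v),Q(v'))$, where $e=(v,v')$ is a random edge independent of $P,Q$. By Theorem~\ref{thm:cert}, the last case has probability at most $\xi$.

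The total error is at most $6\xi\le\eps$, and Lemma~\ref{lem:layout} finishes the proof.\qed

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:new}}
For each constant $r\ge2$, the matching vector codes of~\cite{Efr} have a constant alphabet, at most $2^r$ individually uniform queries, no error on codewords, and length
\[
\Lambda(m)=\exp\exp\big(O((\log m)^{1/r}(\log\log m)^{1-1/r})\big).
\]
They thus form an exact family. Take $r=t+2$, so that $\log\log\Lambda(m)\le(\log m)^{1/(t+1)}$ for large $m$. Put $g=\lceil\log k\rceil$ and $d=\lceil2^{2(\log\log\log k)^t}\rceil$. Then $\Lambda(g)=k^{o(1)}$ and $\Lambda(d)=(\log k)^{o(1)}$, so Theorem~\ref{thm:transfer} applies with $\eps=1/12$. The error at radius $1/16$ is at most $1/3$. Since $(\log\log k)^C\le2^{(\log\log\log k)^t}$ for large $k$, Theorem~\ref{thm:main} follows.

For Corollary~\ref{cor:new}, choose $g$ and $d$ with $\log\log g\sim a(\log\log k)^{1/2}$ and $\log\log d\sim a(\log\log g)^{1/2}$, where $a>0$ is a small constant. Then $g\ge\log k$, $\Lambda(g)=k^{o(1)}$ and $\Lambda(d)=g^{o(1)}$, and Theorem~\ref{thm:transfer} applies again.\qed

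\section{From Short RLDCs to LDCs}
In this section we prove Theorem~\ref{thm:equiv}. One direction is immediate. If $\Lambda(m)\le m^A$ for large $m$, apply Theorem~\ref{thm:transfer} with $g=\lfloor k^{1/(AC)}\rfloor$ and $d=\lfloor g^{1/(AC)}\rfloor$, and take $\eps$ and $\delta$ small. The other direction follows from the next theorem, by taking $k=\poly(m)$ and fixing any surplus message bits.

\begin{theorem}\label{thm:converse}
Fix $\Sigma$, $\eta,\delta>0$ and $c,s$ with $c-s>1/2$. For large $k$, a $3$-query RLDC $\mc C\colon\bits^k\to\Sigma^n$ with these parameters and $n\le k^{2-\eta}$ yields an LDC over $\Sigma$ with at least $k^{\eta/3}$ message bits, length $O(n)$, $O(1)$ queries, radius $\Omega(1)$ and success probability $2/3$.
\end{theorem}

\subsection{A Shattering Lemma}
The following is a version of the bounds in~\cite{ABCH,RV}. We include a short proof.

\begin{lemma}\label{lem:shatter}
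Let $1\le|S|\le2^k$ and $0<\gamma\le1$. Let $\mc F$ be a finite family of functions $S\to[0,1]$ such that any two distinct points differ by at least $\gamma$ under some $f\in\mc F$. Let $J\in\mathbb N$ and $\beta=\gamma/(2J+3)$. Then, for some
\[
m\ge\frac{k^{-1/J}\log|S|}{\log(3|\mc F|/\beta)},
\]
there are $f_1,\dots,f_m\in\mc F$ and thresholds $\theta_1,\dots,\theta_m$ with the following property. For each $y\in\bits^m$, some $x_y\in S$ has $f_j(x_y)\le\theta_j$ whenever $y_j=0$ and $f_j(x_y)\ge\theta_j+\beta$ whenever $y_j=1$.
\end{lemma}
\begin{proof}
Put $\tilde f=\lfloor f/\beta\rfloor$ and $\alpha=k^{-1/J}$. A \emph{cut} is a pair $(f,\ell)$ with an integer $0\le\ell\le1/\beta$. Its two sides are $\{\tilde f<\ell\}$ and $\{\tilde f>\ell\}$. A set $S'\subseteq S$ \emph{shatters} a set of cuts if every choice of their sides contains a point of $S'$. We show by induction that each nonempty $S'$ shatters at least $|S'|^\alpha$ sets of cuts. This suffices, as there are at most $(3|\mc F|/\beta)^m$ sets of at most $m$ cuts.

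A singleton shatters the empty set. If $|S'|\ge2$, some $\tilde f$ takes two values on $S'$ that differ by at least $2J+2$. Let $\ell_0$ be an integer median of $\tilde f$ on $S'$. By symmetry, assume that $\tilde f$ takes a value above $\ell_0+J$. Let $p_j$ be the fraction of $S'$ on which $\tilde f>\ell_0+j$. Since $\log(1/p_0)\ge1$ and $\log(1/p_J)\le k$, some $j<J$ has $\log(1/p_{j+1})\le k^{1/J}\log(1/p_j)$. Equivalently, $p_{j+1}^\alpha\ge p_j$.

The cut $(f,\ell_0+j+1)$ has nonempty sides $S_0,S_1\subsetneq S'$ of densities $1-p_j$ and $p_{j+1}$. A set shattered by $S_0$ or by $S_1$ is shattered by $S'$ and does not contain this cut. If it is shattered by both, it is still shattered by $S'$ after the cut is added. So the counts for $S_0$ and $S_1$ add up, and $S'$ shatters at least $|S'|^\alpha((1-p_j)^\alpha+p_{j+1}^\alpha)\ge|S'|^\alpha$ sets.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:converse}}
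The code is injective, so $k=O(n)$. View the decoder for $i$ as a random decision tree of depth $3$. A tree mentions at most $\Delta=1+|\Sigma|+|\Sigma|^2$ positions. Let $\mu_i(u)$ be the probability that it mentions $u$. Call $u$ \emph{heavy} if $\mu_i(u)>n^{-1/2}$, \emph{light} if $\mu_i(u)\le\Delta/(\delta n)$, and \emph{medium} otherwise. At most $\Delta\sqrt n$ positions are heavy, and at most $\delta n$ are not light.

A run has \emph{type $0$} if it reads no heavy position, \emph{type $1$} if it reads a heavy and a light position, and \emph{type $2$} otherwise. Let $p^\tau_{i,b}(w)$ be the probability that the run on $w$ has type $\tau$ and outputs $b$. We define two families of functions of the message $x$.
\begin{itemize}
\item $\mc F_0$ consists of the $2k$ functions $p^0_{i,b}(\mc C(x))$.
\item $\mc F_1$ consists of the functions $f_{i,b,\pi}(x)=\max_wp^1_{i,b}(w)$. Here $\pi$ assigns symbols to the heavy positions, and $w$ ranges over the words that equal $\pi$ on the heavy positions and $\mc C(x)$ on the light ones. We have $\log|\mc F_1|=O(\sqrt n)$.
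\end{itemize}

\paragraph{The two families separate the messages.}
Suppose $x_i=b\ne x'_i$, and let $\pi$ be the heavy part of $\mc C(x)$. Every word that equals $\mc C(x')$ on the light positions is $\delta$-close to $\mc C(x')$. This gives $f_{i,b,\pi}(x')\le s$. It also gives $p^2_{i,b}(\mc C(x))\le s$, because runs of type $2$ read no light position. Together with completeness, we get
\[
p^0_{i,b}(\mc C(x))+f_{i,b,\pi}(x)\ge c-s,\qquad p^0_{i,b}(\mc C(x'))+f_{i,b,\pi}(x')\le1-c+s.
\]
Put $d_\tau(x,x')=\max_{f\in\mc F_\tau}|f(x)-f(x')|$ and $4\gamma=2(c-s)-1>0$. Then $d_0+d_1\ge4\gamma$ for any two distinct messages.

Take a maximal set of messages with pairwise $d_0$-distance at least $\gamma$. If it has fewer than $2^{k/2}$ elements, then some $d_0$-ball of radius $\gamma$ contains at least $2^{k/2}$ messages, and these have pairwise $d_1$-distance at least $2\gamma$. So Lemma~\ref{lem:shatter} applies to $\mc F_0$ or to $\mc F_1$, with $|S|\ge2^{k/2}$. Use it with a constant $J>6/\eta$, and consider the code $y\mapsto\mc C(x_y)$. To decode $y_j$, it suffices to estimate $f_j(x_y)$ to within $\beta/3$.

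In both cases we will obtain a constant-query decoder that succeeds on codewords with probability $0.9$ and reads each position with probability $O(1/n)$. By a union bound, such a decoder succeeds with probability $2/3$ at a small constant radius.

\paragraph{The case of $\mc F_1$.}
Here $m=\Omega(k^{1-1/J}/\sqrt n)\ge k^{\eta/3}$. Fix $f_{i,b,\pi}$. For a medium position $v$ and $\sigma\in\Sigma$, run a tree with heavy answers from $\pi$, light answers from $\mc C(x)$, and the answer $\sigma$ at $v$. Let $\chi_{v,\sigma}$ indicate that the run reads $v$ and no other medium position, has type $1$, and outputs $b$. Add a dummy $v=*$, mentioned by every tree, to account in the same way for the runs that read no medium position.

\emph{A run of type $1$ reads at most one medium position.} The maximum over $w$ therefore splits over the medium positions:
\[
f_{i,b,\pi}(x)=\sum_v\mu_i(v)\max_{\sigma\in\Sigma}\E[\chi_{v,\sigma}\mid\text{the tree mentions }v].
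\]
Let $W=\sum_v\mu_i(v)\in[1,\Delta+1]$. Sample $v$ with probability $\mu_i(v)/W$, and sample $r$ independent trees conditioned on mentioning $v$. Read all their light positions, and return $W$ times the largest empirical mean of $\chi_{v,\sigma}$ over $\sigma$. This estimator lies in $[0,W]$ and has bias at most $W|\Sigma|/\sqrt r$. For a large constant $r$, the average of $O(1)$ repetitions is within $\beta/3$ with probability $0.9$. One sampled tree mentions a given light position $u$ with probability
\[
\frac1W\sum_v\Pr[\text{the tree mentions $u$ and $v$}]\le(\Delta+1)\mu_i(u)=O(1/n),
\]
as required.

\paragraph{The case of $\mc F_0$.}
Here $m=\Omega(k^{1-1/J}/\log k)$. Estimate $p^0_{i,b}$ from $O(1)$ runs, stopping a run before it reads a heavy position. The decoder for $y_j$ then reads $u$ with probability $\lambda_j(u)=O(n^{-1/2})$, and $\sum_u\lambda_j(u)=O(1)$. Let $\bar\lambda$ be the average of the $\lambda_j$.

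Assign the indices $j\in[m]$ independently and uniformly to $m'=\lfloor m/(\sqrt n\log n)\rfloor\ge k^{\eta/3}$ classes. The expected size of a class is $h=m/m'\ge\sqrt n\log n$. By Chernoff and union bounds, there is an assignment in which every class $G$ has $|G|\ge h/2$ and, for all $u$,
\[
\sum_{j\in G}\lambda_j(u)\le6h\bar\lambda(u)+O(\log n/\sqrt n).
\]
Restrict to the messages $y$ that are constant on each class, and decode a class through a random member. Position $u$ is now read with probability $O(\bar\lambda(u)+1/n)$. Replace it by $\lceil n\bar\lambda(u)\rceil+1$ copies, of which the decoder reads a random one. The new code has $m'$ message bits and length $O(n)$, and each position is read with probability $O(1/n)$.\qed

\section{The Exponent $3/2$}
\subsection{Proof of Theorem~\ref{thm:large}: The Lower Bound}
Constants in this proof depend only on $\delta$. We show that $k=O(n^{2/3}\log^2|\Sigma|)$. Let $\lambda=C\log|\Sigma|$ for a large constant $C$, and let $p=\lambda n^{-1/3}$. Since $k\le n\log|\Sigma|$, we may assume that $n$ is large and $p\le1$. Let $W\subseteq[n]$ contain each position independently with probability $p$.

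We claim that for all $x$ and $i$, with probability at least $1/2$, every $x'$ with $\mc C(x')|_W=\mc C(x)|_W$ has $x'_i=x_i$. Given the claim, each bit of a uniform $x$ has entropy at most $1/2$ conditioned on $(W,\mc C(x)|_W)$. Hence $k/2\le pn\log|\Sigma|$, which is the desired bound.

\paragraph{Classifying the tests.}
Fix $i$. The decoder samples a \emph{test}, consisting of three distinct positions and a decision rule. Let $\mu(u)$ be the probability that $u$ is read, and order the positions of a test so that $\mu(u_1)\le\mu(u_2)\le\mu(u_3)$. Call the test \emph{anchored} if $\mu(u_1)\le6/(\delta n)$, and let $a$ be the probability of this.

Take messages with $x_i\ne x'_i$. Overwrite $\mc C(x)$ by $\mc C(x')$ on the at most $\delta n/2$ positions with $\mu(u)>6/(\delta n)$, and also on a random set of $\lfloor\delta n/2\rfloor$ positions. A test that is not anchored sees only $\mc C(x')$. An anchored test does so with probability at least $\theta=(\delta/3)^3$. Thus $1-a+\theta a\le1/3$, and so $a\ge2/3+3\gamma$ for $\gamma=2\theta/9$.

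For $j\in[3]$, let $H_j=\{u:\mu(u)>n^{j/3-1}\}$. Then $|H_j|\le3n^{1-j/3}$ and $H_3=\emptyset$. An anchored test has \emph{type $1$} if $u_2\in H_1$, \emph{type $2$} if $u_2\notin H_1$ and $u_3\in H_2$, and \emph{type $3$} otherwise. For a test of type $j$, the positions outside $H_j$ are exactly $u_1,\dots,u_j$. We call this set its \emph{petal}, and note that
\begin{equation}\label{eq:deg}
n\mu(u_l)=O(n^{(l-1)/3})\qquad\text{for }l\le j.
\end{equation}
Put $s_1=s_2=1/3$ and $s_3=0$. Some type $j$ has probability at least $s_j+\gamma$, and we fix it.

\paragraph{Catching a refuting test.}
Fix $x$ and $\pi\in\Sigma^{H_j}$, and let $w_\pi$ be $\mc C(x)$ overwritten by $\pi$. On $w_\pi$ the decoder outputs $1-x_i$ with probability at most $s_j$. So the tests of type $j$ that do not output $1-x_i$ on $w_\pi$, which we call \emph{refuting}, have total probability at least $\gamma$.

Take a maximal list of refuting tests, with repetitions allowed, in which each $u$ appears at most $\lceil n\mu(u)\rceil$ times. Let $R$ be its length. Every refuting test contains a position that has reached its limit, and these positions have total $\mu$-weight at most $3R/n$. Hence $R\ge\gamma n/3$. By~\eqref{eq:deg}, any $l\ge1$ positions of a petal lie together in $O(n^{(j-l)/3})$ petals of the list.

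Let $X$ count the petals of the list that lie inside $W$, so that $\E X=Rp^j=\Omega(\lambda^jn^{1-j/3})$. Janson's inequality~\cite[Theorem 2.18]{JLR} gives $\Pr[X=0]\le\exp(-(\E X)^2/\bar\Delta)$. Here $\bar\Delta$ is the sum of $p^{|P\cup P'|}$ over all ordered pairs of intersecting petals in the list, including the diagonal. We have
\[
\bar\Delta\le\E X\cdot\sum_{l=1}^jO\big(n^{(j-l)/3}p^{j-l}\big)=\E X\cdot O(\lambda^{j-1}),
\]
so $\Pr[X=0]\le\exp(-\Omega(\lambda n^{1-j/3}))$. There are at most $|\Sigma|^{3n^{1-j/3}}$ choices of $\pi$. For large $C$, with probability at least $1/2$, the set $W$ therefore contains the petal of a refuting test for every $\pi$.

Suppose that this happens and that $\mc C(x')|_W=\mc C(x)|_W$. Take $\pi=\mc C(x')|_{H_j}$. The corresponding refuting test sees the same symbols in $w_\pi$ and in $\mc C(x')$, so it outputs $x'_i$ by perfect completeness. Hence $x'_i=x_i$, which proves the claim.\qed

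\subsection{Proof of Theorem~\ref{thm:large}: The Upper Bound}
We use a two-step walk along lines in a Reed--Muller code, in the spirit of the consistency walks of~\cite{CGS,AS}. Let $h=2^{\lceil\sqrt{\log k}\rceil}$ and $m=\lceil\frac12\sqrt{\log k}\rceil$. Take a field $\mathbb F$ with $24mh<|\mathbb F|\le48mh$ and a set $H\subseteq\mathbb F$ of size $h$. Then $|\mathbb F|^m=k^{1/2+o(1)}$. Place the message on $H^m\times H^m$, and extend it to a polynomial $f$ of degree below $h$ in each variable.

Let $T_0$ be the table of $f$. For $a,b,v\in\mathbb F^m$, let $T_1(a,b,v)$ be the polynomial $\lambda\mapsto f(a+\lambda v,b)$, and let $T_2(a,b,v)$ be the polynomial $\lambda\mapsto f(a,b+\lambda v)$. Both have degree at most $mh$. So the tables have at most $k^{3/2+o(1)}$ entries of $k^{o(1)}$ bits.

To decode $(a,b)$, choose $v,v'\in\mathbb F^m$ and $\lambda,\lambda'\in\mathbb F\setminus\{0\}$ uniformly. Put $b'=b+\lambda'v'$ and $a'=a+\lambda v$. Read $f_2=T_2(a,b,v')$, $f_1=T_1(a,b',v)$ and $T_0(a',b')$. Output $f_2(0)$ if it is a bit, $f_2(\lambda')=f_1(0)$ and $f_1(\lambda)=T_0(a',b')$. Otherwise output $\bot$.

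Completeness is perfect, and $(a',b')$ is uniform. Suppose that $T_0$ is correct and $f_2(0)$ is wrong. Since $\lambda'$ is independent of $f_2$, we have $f_2(\lambda')=f(a,b')$ with probability at most $1/24$. Otherwise the first check passes only if $f_1$ is not the correct polynomial, and then the second passes with probability at most $1/24$ over $\lambda$. Lemma~\ref{lem:layout} with $\eps=1/12$ finishes the proof.\qed

\end{document}
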